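# Dynamic Edge Coloring with $\Delta+n^{o(1)}$ Colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study proper edge colorings of a simple $n$-vertex graph of maximum degree at most $\Delta$ under edge insertions and deletions. A static graph can be colored with $\Delta+1$ colors in near-linear time. The known dynamic algorithms for general graphs, however, need time polynomial in $\Delta/x$ to use $\Delta+x$ colors. We show that this trade-off is not inherent, and get two results. (1) A randomized algorithm maintains a $(\Delta+n^{o(1)})$-edge coloring in $n^{o(1)}$ expected amortized update time. (2) For every constant $\delta>0$, it maintains a $(\Delta+\Delta^{\delta}\operatorname{polylog} n)$-edge coloring in $\Delta^{\delta}\operatorname{polylog} n$ expected amortized update time. Both results assume an oblivious adversary, and initialization costs as much as $n\Delta$ updates.

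## 1 Introduction

Edge coloring is among the oldest problems in algorithmic graph theory. A proper edge coloring gives different colors to any two edges that share an endpoint. A simple graph of maximum degree $\Delta$ needs at least $\Delta$ colors, and $\Delta+1$ colors suffice by Vizing's theorem [Viz64]. Such a coloring can be found in near-linear time [ABB+25].

We consider the dynamic version of the problem, in which the coloring must be repaired after every edge insertion or deletion. Bhattacharya, Chakrabarty, Henzinger and Nanongkai [BCHN18], improving on [BM17], maintain $2\Delta-1$ colors in $O(\log\Delta)$ update time. Later work reached $(1+\epsilon)\Delta$ colors in $\operatorname{poly}(\log n,1/\epsilon)$ time [DHZ19, Chr23], and in $\operatorname{poly}(1/\epsilon)$ time when $\Delta$ is large enough [BCPS24a, GP26].

All these $(1+\epsilon)\Delta$ bounds are polynomial in $1/\epsilon$. When $\Delta=n^{\Omega(1)}$, they give only polynomial update time even for $\Delta+\Delta^{0.99}$ colors. Bhattacharya, Costa, Panski and Solomon [BCPS24b] asked whether $\Delta+O(\Delta^{1-\mu})$ colors, for any constant $\mu>0$, can be maintained in polylogarithmic time. Ghaffari and Peng [GP26] note that no subpolynomial update time is known for $\Delta+1$ colors, except in graphs of low degree. Behind both problems is one question: must either the number of extra colors or the update time be polynomial? We show that neither has to be.

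- We give a randomized algorithm that maintains a $(\Delta+n^{o(1)})$-edge coloring in $n^{o(1)}$ expected amortized update time. Both $n^{o(1)}$ terms are $2^{O((\log n)^{3/4}(\log\log n)^{1/4})}$.
- For every constant $\delta>0$, the same algorithm can maintain $\Delta+\Delta^\delta\operatorname{polylog} n$ colors in $\Delta^\delta\operatorname{polylog} n$ expected amortized update time.

Here $\Delta$ is a fixed and known bound on the degrees, and the updates do not depend on the algorithm's random choices. Update time $U$ means that any $t$ updates, together with initialization, take expected time $O((t+n\Delta)U)$. The coloring is stored explicitly and is always proper. We do not obtain polylogarithmic update time or exactly $\Delta+1$ colors.

**Perspective.** Most dynamic edge coloring algorithms follow one of two approaches. The first extends an arbitrary partial coloring to one more edge. With $\Delta+x$ colors, this may require $\Omega((\Delta/x)\log(xn/\Delta))$ recolorings [CHL+18]. The second keeps the coloring close to random, and sampling fluctuations then stop it at about $\sqrt\Delta$ extra colors (see [GP26]). We also begin with a random structure, but we pass its errors down a hierarchy of ever sparser vertex sets, where they cancel.

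**Other Related Work.** For $(1+\epsilon)\Delta$ colors there is a deterministic algorithm with subpolynomial update time [Chr26], and an algorithm against adaptive adversaries based on the local lemma [HMR+26]. Graphs of arboricity $a$ admit $\Delta+O(a)$ colors in polylogarithmic update time [BCPS24b, CRV24]. The number of recolorings per update is studied in [SK26].

**Organisation of the rest of the paper.** Section 2 explains the ideas and where they come from. Section 3 contains the algorithm and its analysis, and Section 4 lists open problems. Appendix A proves the variant of dynamic expander decomposition that we use.

## 2 Our Techniques for Dynamic Edge Coloring

We build on two ideas from the *vertex* coloring algorithms of [BCHN18]. The first is to write colors as tuples, and to nest the neighbors of a vertex by the length of the prefix they share with it. The second is to resolve a conflict by passing it in one fixed direction through a hierarchy of levels.

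**Warmup I: Working in stages.** Suppose that we can partially color a $D$-regular graph with $q\approx(1-1/z)D$ colors, so that every vertex misses only $z^{O(1)}$ of them. The uncolored edges then have maximum degree $D-q+z^{O(1)}$. We can recurse on them with fresh colors and waste almost nothing.

A stage may spend $z^{O(1)}$ time per update. However, it must change its set of uncolored edges far fewer than $z$ times per update, since these factors multiply across stages.

**Warmup II: A regular bipartite expander.** We split the palette into small blocks and name the blocks by tuples over $[\lambda]=\{1,\dots,\lambda\}$. Each vertex draws a random tuple as its label. Its level, with respect to a block, is essentially the length of the common prefix of the two tuples.

For each block, we color most vertices by alternating paths, which we cut short as in [DHZ19]. The defects are passed to a small set of vertices at level 0. For each color, level $i$ then matches its own vertices by short augmenting paths, borrowing a few vertices from level $i+1$. The levels shrink geometrically, and the last one is so sparse that it may stay uncovered. This is a dynamic counterpart of iterative absorption in combinatorics [KO13, BKLO16].

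The tuples are essential here. With independent random levels of density below $1/\sqrt D$, the endpoints of a typical edge would share no block at that level. With tuples, one look at two labels tells us whether an edge can serve level $i$. If it can, it can do so for a whole subtree of blocks.

**An overview of the final algorithm.** We partition a general graph into bipartite expanders and a remainder of small degree, following [SW19, BBG+22]. For each color, every vertex is handed to at most one expander. The color can cover both sides of an expander only if the two sides receive almost equally many vertices.

Random choices are not accurate enough for this. We correct them by local search on an auxiliary multigraph. The fact that local search gives low discrepancy on expanders is due to Gupta et al. [GGK+22]. We apply it at several scales so that it can be implemented quickly. We also use batching in the style of [BS80], and shortest augmenting paths [HK73] with a local analysis similar to that of [OZ14].

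## 3 A Randomized Dynamic Algorithm for $\Delta+n^{o(1)}$ Edge Coloring

**Theorem 3.1.** *For every integer $k\ge5$, there is a randomized algorithm that maintains a proper edge coloring of a simple graph of maximum degree at most $\Delta$ with $\Delta+\Delta^{O(1/k)}(\log n)^{O(k)}$ colors. It handles any fixed sequence of $t$ updates in expected time*
$$(t+n\Delta)\cdot\Delta^{O(1/k)}(\log n)^{O(k^3)}.$$

The two results of Section 1 follow by taking $k=\Theta((\log n/\log\log n)^{1/4})$ and $k=\Theta(1/\delta)$.

### 3.1 Notations and preliminaries.

Assume that $n$ is large and $\Delta<n$. For a sufficiently large constant $C$, set
$$R=\lceil\log^C n\rceil,\qquad \lambda=\max\{\lceil\Delta^{1/k^2}\rceil,R^{100}\},\qquad z=\lambda^k,\qquad \theta=z^{-2},\qquad L=\lceil\log_\lambda\Delta\rceil .$$
Thus $z\ge\lambda^5$ and $L\le\min\{k^2,\log n\}$.

"W.h.p." means with probability $1-n^{-c}$, for a constant $c$ as large as needed. We first consider update sequences of polynomial length. By a union bound, our w.h.p. statements then hold after all updates and for all vertices and colors at once. Expected costs are counted only on the event that all these statements hold. Section 3.7 deals with failures and with longer sequences. Dictionaries are balanced search trees.

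Most of this section proves the following theorem, which describes one *stage*.

**Theorem 3.2.** *Let $D$ be an integer with $z^{100}\le D\le\Delta$. There is an integer $q\in[(1-2/z)D,(1-1/z)D]$ and an algorithm with the following guarantees on a dynamic simple graph of maximum degree at most $D$. W.h.p., it maintains a proper partial $q$-edge coloring in which every vertex has at most $D-q+z^{90}$ uncolored edges. Over $t$ updates, with $T=t+nD$, the expected number of changes to the set of uncolored edges is $T\lambda^3R^{O(L)}$. The expected time is $Tz^{O(1)}R^{O(L)}$.*

The volume $\operatorname{vol}(S)$ of a vertex set is the sum of its degrees. A graph has conductance at least $\phi$ if every set $S$ has at least $\phi\min\{\operatorname{vol}(S),\operatorname{vol}(\bar S)\}$ outgoing edges. We use three standard facts.

**Fact A** (Chernoff bound with limited overlap; see [Fin92, GLSS15]). Let $Z$ be a sum of $[0,1]$-valued functions of independent variables, where each variable affects at most $r$ terms. For $0<\epsilon\le1$ and $s>0$, we have $Z=(1\pm\epsilon)\mathbf E Z\pm O(rs/\epsilon)$ with probability at least $1-2e^{-s}$.

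**Fact B** (matrix Bernstein [Tro12]). Let $Z_i$ be independent mean-zero matrices of polynomial dimensions and norm at most $\beta$. Suppose that $\sum\mathbf E Z_iZ_i^\top$ and $\sum\mathbf E Z_i^\top Z_i$ have norm at most $v$. Then w.h.p. $\|\sum Z_i\|=O(\sqrt{v\log n}+\beta\log n)$.

**Fact C** (Cheeger's inequality [Chu97]). If a graph has conductance $\phi$, and its normalized adjacency matrix has second eigenvalue $1-\gamma$, then $\phi^2/2\le\gamma\le2\phi$.

### 3.2 Maintaining the pieces.

**Making the graph regular.** Pad the input with isolated vertices to a multiple of $D$, and take two copies of it. Split the vertices into groups $v_0,\dots,v_{D-1}$. Give each group its own complete bipartite graph on new vertices $a_j,b_j$, where $j\in\mathbb Z_D$.

Suppose that $v_i$ has degree $D-2f$ or $D-2f-1$. For $0\le j<f$, replace the edge $(a_j,b_{i+j})$ by $(v_i,a_j)$ and $(v_i,b_{i+j})$. In the second case, also join $v_i$ to its twin in the other copy.

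The resulting graph $G$ is simple and $D$-regular, and has $O(n)$ vertices. Each update changes $O(1)$ of its edges. It suffices to prove Theorem 3.2 for $G$.

**Lemma 3.3.** *Let $\tau\ge0$. We can maintain a partition of the edges of a loopless multigraph of polynomial size into loose edges and pieces, so that w.h.p. the following hold.*

1. *Each piece is bipartite and has conductance at least $1/R$. Each of its sides has a scale, which is a power of two, and all degrees on that side lie between $\mathrm{scale}/R$ and $\mathrm{scale}$. The left scale exceeds $\tau$ and is at least the right scale.*
2. *Each vertex lies in at most $R$ pieces and has at most $R\tau$ loose edges.*
3. *Once created, a piece only loses edges, and its sides and scales stay fixed. The amortized time and the amortized number of moved edges are $R^{O(1)}$.*

The proof is in Appendix A. We apply the lemma to $G$ with $\tau=D/z^{10}$. When a piece $X$ is understood, $d(v)$ is the degree of $v$ in $X$, and $d$ is the right scale. The minimum left and right degrees are $\delta_1\ge D/z^{11}$ and $\delta_2\ge d/R$.

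A piece is *thin* if $d<z^{55}$, and *thick* otherwise. For a thick piece, define
$$m=m(d)=\lfloor\log_\lambda(d/z^{55})\rfloor,\qquad N_i=\theta\lambda^{-i}|E(X)|/D\quad(0\le i\le m).$$
Since $G$ is simple, $|E(X)|\ge\delta_1\delta_2$. Together with $d\le2D$, this gives
$$\lambda^{-m}\delta_1\delta_2/D\ge z^{43},\qquad N_m\ge z^{41},\qquad N_m\ge z^{53}|E(X)|/(2D^2). \tag{1}$$

**Data structures.** Each vertex $v$ maintains the following.

- Its edges occupy $D$ *positions*, and an edge keeps its position until it is deleted. A position is loose, or belongs to a piece, according to its edge.
- The pieces containing $v$ have distinct *indices* in $[R]$. The edges of thin pieces with right endpoint $v$ have distinct *numbers* in $[z^{56}]$. An index or number is kept as long as it is needed.
- Its *home* is a piece containing at least $\rho D$ of its edges, where $\rho D=\lfloor D/(4R)\rfloor$. When this fails, $v$ picks a new home containing at least $D/(2R)$ of its edges. Such a piece exists by Lemma 3.3. Exactly $\rho D$ positions of the home are *reserved*, and one that leaves the home is replaced by another.

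A position is *touched* when its edge is replaced or moved, when its reserved status changes, or when its vertex changes home. A change of home touches $D$ positions, and follows at least $D/(4R)$ edge moves or deletions at that vertex. So there are $TR^{O(1)}$ touches in all.

Nothing so far depends on the random choices below. We therefore regard all of it as fixed.

### 3.3 Labels and slots.

Let $Q$ be the largest power of $\lambda$ that is at most $D/(2z^7)$. Put $B=\lfloor(1-1/z)D/Q\rfloor$ and $q=BQ$. Then $z^7\le B\le z^8$, and $q$ lies in the range required by Theorem 3.2.

We split the $q$ colors into $Q$ *blocks* of size $B$, named by the tuples of length $\log_\lambda Q$ over $[\lambda]$. Every vertex draws a uniformly random tuple as its *label*. A *slot* is a pair $(v,b)$ of a vertex and a block. Its *depth* is the length of the longest common prefix of $b$ and the label of $v$.

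At initialization, each slot independently draws two uniform positions of its vertex, called *first* and *second*. It also draws a role:

| Role | Probability |
|---|---|
| core | $\theta$ |
| port of class $j$, for each $0\le j\le R$ | $\theta/\lambda$ |
| switch | $\theta/\lambda$ |
| dock | $\theta/\lambda^2$ |
| tip number $j$, for each $j\in[z^{56}]$ | $z^{30}/D$ |
| plain | the remaining probability $\pi_0=1-O(\theta)$ |

Some ports are then converted to *hubs*. Consider each $i\in[R]$ and each power of two $d\in[z^{55},2D]$ with $m(d)$ at most the depth of the port. The port becomes a $(d,i)$-hub with probability $d/(DR^3)$. These outcomes are disjoint and have total probability at most $4/R^2$. A hub keeps its class but is no longer called a port.

Informally, plain slots do the bulk of the work, cores form the levels, and ports join consecutive levels. Switches and docks serve for balancing. Hubs and tips are the slots we are willing to waste. Every slot is a hub or a tip with the same probability $\sigma$. Since $\lambda^{-m(d)}d<\lambda z^{55}$, we have $z^{86}/D\le\sigma\le2z^{86}/D$.

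A switch *selects* its first position, unless that position is reserved, in which case it selects its second. For a piece $X$ containing $v$, we use the following terms.

- A plain, core or port slot $(v,b)$ is a slot *of $X$* if its first position belongs to $X$. If $X$ is thick, the *level* of a core or port of $X$ is $\min\{\text{depth},m\}$.
- A switch is a *guest* of $X$ if its selected position belongs to $X$. If $X$ is the home of $v$, then all switches and docks of $v$ are guests of $X$. So are all plain, core and port slots of $v$ whose first position is loose.
- A $(d,i)$-hub of $v$ is a *hub of $X$* if $v$ is on the right of $X$, the right scale is $d$, and $X$ has index $i$ at $v$.

Since $d(v)\ge\rho D$ in the home, for every value of the label we have
$$\Pr[(v,b)\text{ is a guest of }X]=O(R/\lambda)\cdot\theta\, d(v)/D. \tag{2}$$

We use two kinds of independence. For a fixed block, different vertices are independent. Given the labels, all slots are independent.

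### 3.4 Balancing the two sides of a piece.

For each color, we now decide which piece must cover each vertex.

**Lemma 3.4.** *For every block $b$ and color $\alpha\in b$, we can maintain a matching of loose edges colored $\alpha$, and an assignment of vertices to pieces, with these properties.*

1. *If $(v,b)$ is a hub or a tip, then $v$ is neither matched nor assigned. Every other vertex is either matched or assigned to exactly one piece.*
2. *The vertices assigned to $X$ are those whose slot is a plain, core or port slot of $X$, together with some whose slot is a guest of $X$.*
3. *W.h.p., the numbers of left and right vertices assigned to a thick piece differ by at most $N_m/z$.*

*Over all colors, the expected number of changes is $TR^{O(L)}$, and the expected time is $Tz^{O(1)}R^{O(L)}$.*

**Links.** We build a loopless multigraph $\Gamma$, whose edges we call *links*. Each side $x$ of each piece has three nodes $x^+,x^-,x^=$. Write $h(v)$ for the side of the home of $v$ that contains $v$.

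- A position of $v$ that belongs to a piece other than its home gives a *transfer link*. It joins $h(v)^-$ to $x^+$, where $x$ is the side of that piece containing $v$.
- A loose edge $(u,w)$, with its endpoints in any fixed order, gives a *loose link* joining $h(u)^-$ to $h(w)^=$.

Each touch changes $O(1)$ links.

**Marks.** For each color, a link is *forced*, has a *grade* $j\in[L]$, or is unmarked. Put $\mu_j=\theta/\lambda^{j+1}$ and $\mu=\sum_j\mu_j$. The *rate* of the mark "forced" is $1-\sigma-\mu$, and the rate of grade $j$ is $2\mu_j$. Marks are given as follows.

- A plain, core or port slot forces the transfer link at its first position, if there is one, for all colors of its block.
- A switch marks the transfer link at its selected position, if there is one, for all colors of its block. It draws this mark once. With $\kappa=(1+\rho)\theta/\lambda$, the mark is grade $j$ with probability $2\mu_j/\kappa$, and forced with probability $(\theta/\lambda+\theta/\lambda^2-\mu)/\kappa$.
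- An edge that becomes loose picks a uniform color from the blocks in which both its endpoints have docks. For this color only, it draws each mark of rate $\nu$ with probability $\nu q/D$. The mark is suppressed while an adjacent loose edge has picked the same color.

In both random rules the probabilities sum to less than one. The remaining outcome is no mark.

For each color, forced links are *on* and unmarked links are *off*. The algorithm chooses the state of the graded links. By construction, at most one link arising from a given vertex of $G$ is on.

If a loose link is on for $\alpha$, its edge gets color $\alpha$. If a transfer link of $v$ is on, then $v$ is assigned to the piece of that position. Every remaining vertex whose slot is not a hub or a tip is assigned to its home. This gives parts 1 and 2 of Lemma 3.4.

**Claim 3.5.** *There is an event $\mathcal E$, holding w.h.p., with the following property. Fix a time, a set $E'$ of links, a color $\alpha$, a mark of rate $\nu$, and $s\ge1$. Except with probability $O(e^{-s})$, either $\mathcal E$ fails or the number of links in $E'$ with this mark for $\alpha$ is*
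$$(1\pm O(z^{-3}))\,\nu|E'|/D\pm O(z^9s).$$

*Proof.* We treat the two kinds of links separately. Let $\epsilon=z^{-3}$, and let $b$ be the block of $\alpha$.

The position of a transfer link is not reserved, so a switch selects it with probability $(1+\rho)/D$. Hence the link has the mark with probability exactly $\nu/D$. Each vertex contributes at most one marked transfer link, independently of the other vertices. Fact A applies.

For loose links, put $\eta=\theta/\lambda^2$, so that $\eta^2\ge z^{-5}$. Let $\mathcal E$ say that any two vertices have docks in $(1\pm\epsilon)\eta^2Q$ common blocks, and that no vertex ever has more than $R$ loose edges that picked the same color. This event holds w.h.p.

By Fact A with $r=D$, the number of edges of $E'$ with docks in $b$ at both ends is $(1\pm\epsilon)\eta^2|E'|\pm O(Ds/\epsilon)$. Condition on the docks. Each such edge independently draws $\alpha$ and the mark with probability $(1\pm2\epsilon)\nu/(\eta^2D)$. A second use of Fact A gives the estimate before suppression.

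Given that an edge picks $\alpha$, another loose edge at a specified endpoint does so with probability at most $2R\tau/(\eta^2q)\le\epsilon$. For each vertex, count the marks in question that are suppressed at that vertex, and truncate the count at $R$. The choices of one edge affect only two counts. By Fact A, the counts sum to $O(\epsilon\nu|E'|/D+z^9s)$. On $\mathcal E$ the truncation has no effect. ∎

**Claim 3.6.** *Within the cost bounds of Lemma 3.4, we can set the graded links so that w.h.p., for every color, the number of on links at each node $y$ is*
$$(1-\sigma)\deg_\Gamma(y)/D\pm\bigl(z^{12}+\deg_\Gamma(y)/D^2\bigr).$$

*Proof.* Apply Lemma 3.3 to $\Gamma$ with threshold $0$, so that every link lies in a piece. This decomposition is independent of the marks. Fix one of its pieces $Y$ and a color.

Let $\omega_j(y)=\mu_j\cdot\mathrm{scale}(y)/D$. Let $J$ be the first grade with $\omega_j<z^{11}$ on the right side, or $J=L$ if there is none. Counting the links of $Y$ at $y$, define
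$$e_j(y)=\#\text{forced}+\#(\text{on, of grade}\le j)+\tfrac12\#(\text{of grade}>j)-(1-\sigma)\deg_Y(y)/D.$$
Give left nodes the sign $+$ and right nodes the sign $-$. The signed sum of $e_j$ over all nodes is zero. We maintain, for $1\le j\le J$,
$$|e_{j-1}(y)|\le\omega_j(y)/\lambda+z^{10}. \tag{3}$$
For $j=1$, this follows from Claim 3.5 with $s=R$.

*Grades $j<J$.* Let $F$ be the multigraph of grade-$j$ links of $Y$. Apply Claim 3.5 to the links leaving each node set $S$, with $s=R|S|$, and take a union bound over $S$. The additive error is at most $z^{10}|S|$, whereas $\omega_j\ge z^{11}$ on both sides. So w.h.p. $F$ has conductance at least $1/(2R)$, and $\omega_j(y)/R\le\deg_F(y)\le3\omega_j(y)$.

Put $c=\lambda^{-2}$ and $g=c/R^3$. Let $f(y)=\pm e_j(y)/\omega_j(y)$, with the sign of $y$, and let $\hat f$ be $f$ clipped to $[-c,c]$. The *gap* of a link is $\hat f$ at its left end minus $\hat f$ at its right end. We maintain:

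> **Invariant.** A link of $F$ with gap above $2g$ is off. A link of $F$ with gap below $-2g$ is on.

We claim that the invariant implies $|f|<c$, which gives (3) for $j+1$. Suppose that $f\ge c$ at some node; the other case is symmetric. For $0\le i<R^3/2$, the set $S_i=\{y:f(y)\ge c-2gi\}$ is nonempty and has positive signed sum of $e_j$. In particular, it is a proper subset. Let $M_i=\min\{\operatorname{vol}_F(S_i),\operatorname{vol}_F(\bar S_i)\}$.

By (3), $|e_{j-1}(y)|\le(2R/\lambda)\deg_F(y)$. Since the total signed sum is zero, the signed sum of $e_{j-1}$ over $S_i$ is at most $(2R/\lambda)M_i$. Now pass from $e_{j-1}$ to $e_j$. A link inside $S_i$ contributes nothing, and a link leaving $S_i$ contributes $\pm1/2$. By the invariant, the contribution is $-1/2$ if the other end is outside $S_{i+1}$. Therefore
$$0<(2R/\lambda)M_i-M_i/(4R)+\operatorname{vol}_F(S_{i+1}\setminus S_i).$$
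So $\operatorname{vol}_F(S_{i+1}\setminus S_i)\ge M_i/(5R)$. This can hold for only $O(R\log n)$ consecutive values of $i$, a contradiction.

After an update, we restore the invariant grade by grade in increasing order. To *examine* a link, turn it off if its gap exceeds $g$, and turn it on if its gap is below $-g$. New links start off and are examined. A *tick* at $y$ is a unit change in one of the counts defining $e_j(y)$, or in $\lfloor(1-\sigma)\deg_Y(y)/D\rfloor$. After every $\lfloor g\omega_j(y)/10\rfloor$ ticks, we examine all links of $F$ at $y$. This costs $O(1/g)$ examinations per tick. When no examination is pending, each end of a link has drifted by less than $g/2$ since the link was last examined. So the invariant holds.

To count flips, let $\psi$ be the convex function with $\psi(0)=0$ whose derivative at $x$ is $x$ clipped to $[-c,c]$. Use the potential
$$\Phi=\sum_y\omega_j(y)\,\psi(f(y))\ge0,$$
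regarding all errors as zero before $Y$ is created. A flip lowers $\Phi$ by at least $g-z^{-11}\ge g/2$. Any other change of $e_j(y)$ raises $\Phi$ by at most $c$ per unit. Hence the number of flips is at most $2R^3$ times the total variation of $e_j$ caused by marks, degrees and lower grades.

*Grades $j\ge J$.* Each left node sets its links of these grades so that its number of on links is as close as possible to $\lfloor(1-\sigma)\deg_Y(y)/D\rfloor$. This takes $O(1)$ flips per change in that target, in the marks, or in the lower grades.

By Claim 3.5, a node has between $\omega_J/R-z^{10}$ and $3\omega_J+z^{10}$ such links. By (3), the final error is at most $1+2z^{10}$ on the left, and at most $3\omega_J+2z^{10}$ on the right. On the right, either $\omega_J<z^{11}$, or $J=L$ and $3\omega_J\le\deg_Y(y)/D^2$. Summing over the at most $R$ pieces at $y$ gives the stated accuracy.

*Total cost.* A link has $O(1)$ marks in expectation over all colors. Changing the reserved status of a position changes $O(1)$ marks in expectation. The arrival or departure of a loose edge changes the suppression of at most two others.

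A unit change in degree changes each of the $q$ targets by at most $1/D$. Since $Y$ only shrinks, a rounded target changes at most (initial degree)$/D$ times. The $q$ ticks for each such change are charged to the creation of $Y$. We store only nonzero counters. Each grade multiplies the number of changes by $O(R^3)$, and the bounds follow. ∎

*Proof of Lemma 3.4.* Only part 3 remains. Let $x$ be a side of a thick piece $X$, and let $V_x=\{v:h(v)=x\}$. Counting positions gives
$$D|V_x|+\deg(x^+)-\deg(x^-)-\deg(x^=)=|E(X)|.$$
Writing $\mathrm{on}(y)$ for the number of on links at $y$, the number of vertices assigned to side $x$ is
$$\#\{v\in V_x:(v,b)\text{ is not a hub or tip}\}+\mathrm{on}(x^+)-\mathrm{on}(x^-)-\mathrm{on}(x^=).$$
W.h.p. the first term is $(1-\sigma)|V_x|\pm O(\sqrt{\sigma|V_x|\log n}+\log n)$. Each of $D|V_x|$ and the three degrees is at most $|E(X)|/\rho$. Put $W=|E(X)|/D^2$. By Claim 3.6, the number of assigned vertices is
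$$(1-\sigma)|E(X)|/D\pm O\bigl(z^{12}+RW+\sqrt{z^{87}W}\bigr).$$
By (1), the error is $O(N_m/z^3)$. The main term is the same for both sides. ∎

### 3.5 Distributing the edges of a piece.

We split each piece into *channels*, and each channel into graphs of small degree. A channel specifies a set $A(v)$ of blocks for each vertex. Each of its edges $(u,w)$ holds an independent uniform block of $A(u)\cap A(w)$, if this set is nonempty. The graph of block $b$ consists of the vertices with $b\in A(v)$ and the edges holding $b$.

When a thick piece $X$ is created, each edge independently joins at most one of the following channels.

- **The base channel.** Let $\pi=\pi_0+(R+1)\theta/\lambda$. An edge joins with probability
$$p_0=\Bigl(1-\frac{\theta}{4\lambda}\Bigr)\frac{q}{D}\cdot\frac{\pi^2}{\pi_0}.$$
We put $b\in A(v)$ if $(v,b)$ is plain, a port or a hub, and its first position belongs to $X$. The graph of block $b$ is called $H_b$.
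- **The channel of level $i$, for $0\le i\le m$.** An edge joins with probability $p=\lambda^3\theta$. The *exits* are the ports of $X$ of level $i+1$ if $i<m$, and the hubs of $X$ if $i=m$. We put $b\in A(v)$ if $(v,b)$ is a core or port of $X$ of level $i$, or an exit, or (when $i=0$) a guest of $X$. Each edge also picks a uniform color within its block. The graph for color $\alpha$ is called $H_{i,\alpha}$.

These probabilities sum to at most $(1-1/z)(1+O(\theta))+R\lambda^3\theta<1$. We call a vertex of one of these graphs plain, a core, and so on, according to its slot.

A thin piece has one channel containing all its edges. At a left vertex $u$, the set $A(u)$ consists of the blocks whose slot is a plain, core or port slot of $X$, or a guest of $X$. At its right endpoint, an edge uses the blocks whose slot is a tip with the number of that edge.

**Lemma 3.7.** *Let $K=\lambda^3D/q$ and $\zeta=R^2/\lambda$. W.h.p. the following hold.*

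1. *Every vertex of $H_b$ has at most $2B$ neighbors, of which at most $B$ are plain. At least $B$ of its neighbors are plain or level-0 ports of class 0. It also has a level-0 port neighbor of every class.*
2. *Every vertex of $H_{i,\alpha}$ has $(1\pm\zeta)K$ core neighbors and at most $\zeta K$ others. Each side has $(1\pm\zeta)N_i$ cores and at most $\zeta N_i$ other vertices.*
3. *In $H_{i,\alpha}$, every left vertex has an exit neighbor of every class. The right side has at least $N_i/(2\lambda^2)$ exits of every class. If $i<m$, both statements also hold with the sides exchanged.*
4. *In each graph of a thin piece, left degrees lie in $[B,2B]$, and right degrees are at most one.*

*Proof.* We use Chernoff bounds in three steps.

*Step 1: Common blocks.* Fix the labels and an edge $(u,w)$ of a thick piece. In the base channel,
$$|A(u)\cap A(w)|=(1\pm z^{-3})\,Q\pi^2d(u)d(w)/D^2.$$
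At level $i$, the intersection is empty unless the two labels agree on their first $i$ coordinates. If they agree, consider the $Q\lambda^{-i}$ blocks with that prefix. By (2), such a block lies in $A(v)$, for $v\in\{u,w\}$, with probability
$$\theta\,\frac{d(v)}D\,\bigl(\mathbf 1[\min\{\text{depth},m\}=i]+O(R/\lambda)\bigr).$$
Both indicators equal one for all but a $2/\lambda$ fraction of these blocks. Hence
$$|A(u)\cap A(w)|=(1\pm O(R/\lambda))\,Q\lambda^{-i}\theta^2d(u)d(w)/D^2. \tag{4}$$
By (1), the means in this step are at least $z^{30}$, so the estimates hold w.h.p.

*Step 2: Neighborhoods.* Fix a block $b$, with the labels random again. Suppose that each slot $(w,b)$ on one side has a certain type with probability $\nu d(w)/D$, where $\nu\ge\theta\lambda^{-m}/z$. Then, for every $u$ on the other side, w.h.p.
$$\sum_{w:\,(u,w)\in E(X)}\mathbf 1[(w,b)\text{ has the type}]\cdot\frac D{d(w)}=(1\pm z^{-3})\,\nu d(u). \tag{5}$$
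Indeed, the terms are independent because $G$ is simple. The mean is at least $\nu\delta_1\delta_2/D\ge z^{40}$ times the largest term. Likewise, the side has $(1\pm z^{-3})\nu|E(X)|/D$ slots of the type. One-sided bounds on the probability give the corresponding one-sided conclusions.

*Step 3: Edges.* Fix all labels and slots, so that the edges choose independently. By Steps 1 and 2, the expected number of neighbors of a given type is
$$(1\pm O(z^{-3}))\Bigl(1-\frac\theta{4\lambda}\Bigr)\frac{\nu B}{\pi_0}\ \text{ in }H_b,\qquad (1\pm O(R/\lambda))\,\frac{\nu K}{\theta\lambda^{-i}}\ \text{ in }H_{i,\alpha}.$$

In $H_b$, we have $\nu=\pi$ for all vertices and $\nu=\pi_0$ for the plain ones. For each class of level-0 ports, $\nu\ge0.9\,\theta/\lambda$. Since $B\ge z^7$, w.h.p. the number of plain neighbors lies in $[(1-\theta/(2\lambda))B,B]$. Each class supplies at least $\theta B/(2\lambda)$ further neighbors. This proves part 1.

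In $H_{i,\alpha}$, the ratio $\nu/(\theta\lambda^{-i})$ is $1\pm1/\lambda$ for cores, and $O(R/\lambda)$ for all other vertices together. It is at least $0.9/\lambda^2$ for each class of exits on the relevant sides. Since $K\ge\lambda^3$, parts 2 and 3 follow.

In a thin piece, an edge with left end $u$ has $(1\pm O(\theta))Qz^{30}d(u)/D^2\ge z^{10}$ blocks to choose from. For a fixed block, $(1\pm\theta)z^{30}d(u)/D$ edges at $u$ have the appropriate tip at their right end. So w.h.p. the degree of $u$ is $(1\pm O(\theta))D/Q$. This lies in $[B,2B]$, because $(1+1/z)B\le D/Q\le(1+3/z)B$. Finally, a tip serves only the one edge with its number. ∎

**Lemma 3.8.** *W.h.p., every set $S$ of at most $0.6N_i$ vertices on one side of $H_{i,\alpha}$ has at least $(1+R^{-3})|S|$ core neighbors.*

*Proof.* Let $M$ be the left-by-right matrix with entry $1/\sqrt{d(u)d(w)}$ on each edge $(u,w)$ of $X$. Its top singular vectors $x,y$ have entries $\sqrt{d(\cdot)/|E(X)|}$. By Fact C, the matrix $M'=M-xy^\top=(I-xx^\top)M$ has norm at most $1-1/(2R^2)$.

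A vertex $v$ is a core of $H_{i,\alpha}$ independently with probability $a(v)=\nu d(v)/D$, where $\nu=(1\pm1/\lambda)\theta\lambda^{-i}$. Let $\Lambda_1,\Lambda_2$ be the diagonal matrices for the two sides, with entry $a(v)^{-1/2}$ at cores and $0$ elsewhere.

Each column $c_w$ of $M'$ has squared norm at most $1/\delta_1$. So $\|c_w\|^2/a(w)\le z^{-40}$ by (1). Apply Fact B to $\sum_w(\Lambda_2(w,w)^2-1)c_wc_w^\top$, with $\beta=v=z^{-40}$. We get $\|M'\Lambda_2\|^2\le\|M'\|^2+1/z$.

By (5), each row of $M\Lambda_2$ has squared norm at most $2/\delta_2$. Also $\|\Lambda_2y\|^2\le2$, and $x(u)^2\le1/\delta_2$ because $G$ is simple. So each row of $M'\Lambda_2$ has squared norm at most $8/\delta_2$. The same argument, applied to these rows, gives
$$\|\Lambda_1M'\Lambda_2\|^2\le\|M'\|^2+2/z.$$

Now fix all labels and slots. Let $Z$ be the left-by-right adjacency matrix of the cores of $H_{i,\alpha}$. By (4), each entry of $\mathbf EZ$ is within a factor $1\pm O(R/\lambda)$ of the corresponding entry of $K\Lambda_1M\Lambda_2$. The latter matrix is nonnegative and has norm at most $3K$. So the two matrices differ by $O(R/\lambda)K$ in norm. Fact B also gives $\|Z-\mathbf EZ\|=O(\sqrt{K\log n})$.

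Thus $Z$ is within $(1-1/(2R^2)+O(R/\lambda))K$ of the rank-one matrix $K\Lambda_1xy^\top\Lambda_2$. This bounds its second singular value. All degrees in the core graph are $(1\pm\zeta)K$, so Fact C shows that the core graph has conductance at least $1/(6R^2)$.

Suppose first that $S$ consists of cores, and let $S'$ be its set of core neighbors. We may assume $|S'|<0.7N_i$. In the core graph, both $S\cup S'$ and its complement have volume at least $\operatorname{vol}(S)$. Exactly $\operatorname{vol}(S')-\operatorname{vol}(S)$ edges leave $S\cup S'$. Hence $|S'|\ge(1+1/(7R^2))|S|$.

For general $S$, this suffices unless $S$ contains at least $|S|/\sqrt\lambda$ vertices that are not cores. In that case, by part 2 of Lemma 3.7, those vertices alone have at least $|S|/(2\zeta\sqrt\lambda)\ge2|S|$ core neighbors. ∎

**Lemma 3.9.** *The graphs of all channels can be maintained with $T\lambda^3R^{O(1)}$ changes and in $Tz^{O(1)}$ time, in expectation.*

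*Proof.* Consider the channel of level $i$ in a thick piece, taking $i=0$ for the base channel. When the piece is created, we fix a set $A^+(w)$ for each right vertex $w$. If $d\ge\rho D$, it contains all blocks of depth at least $i$ at $w$. Otherwise, it contains those among them whose slot is a hub of $X$ or has one of its two positions in $X$.

In the second case, $X$ is never the home of $w$. Since $X$ only shrinks, $A(w)\subseteq A^+(w)$ holds at all times. W.h.p. $|A^+(w)|=O(RQ\lambda^{-i}d/D)$. For an edge of a thin piece, we use its set of tips in place of $A^+(w)$.

Each edge of the channel whose labels agree on $i$ coordinates, and each edge of a thin piece, draws a sequence of independent uniform blocks from $A^+(w)$. It always holds the first one lying in $A(u)\cap A(w)$. This gives the required distribution at every fixed time. By the proof of Lemma 3.7, each entry qualifies with probability at least $z^{-16}$. So w.h.p. only the first $z^{17}$ entries are ever needed, and we store only these.

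We index the slots of each vertex by position, hub type and tip number. We index the stored entries by piece, endpoint and block. Creating a piece then takes $z^{O(1)}$ time per edge.

W.h.p. each slot has $z^{O(1)}$ stored entries in a channel. To see this for a thick piece, note that only $O(R\lambda^{-i}d)$ edges at the vertex have a sequence that can contain the block. Each entry equals the block with probability at most $z^{O(1)}\lambda^i/d$. In a thin piece, only $z^{O(1)}$ edges at the vertex can use the block. So a change to one slot is processed in $z^{O(1)}$ time.

The type of a slot changes only when one of its positions is touched. The exceptions are hubs and tips, which enter or leave a channel only together with all the edges that can use them. A touch affects at most $2Q/D\le2/B$ slots in expectation. Each slot lies in $O(1)$ channels and has $O(\lambda^3B)$ edges there.

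If an edge stays in its piece but changes block, then it was incident to an affected slot before the change or is incident to one afterwards. We treat a change of type as the deletion and reinsertion of the vertex with its edges. This gives $O(\lambda^3)$ expected changes per touch. ∎

### 3.6 The recoloring subroutines.

The subroutines below are deterministic. They use only the conclusions of Lemmas 3.4, 3.7 and 3.8. Each repair borrows vertices from a class that has not been used yet, and the next lemma ensures that such a class exists. A *$j$-solution* is a solution that borrows only from classes at most $j$.

**Lemma 3.10.** *Suppose that an instance starts empty and undergoes polynomially many changes, in batches. Suppose that, for $1\le j\le R$, a routine turns any $(j-1)$-solution from $s$ changes ago into a $j$-solution of the current instance, at cost $O(sr)$. Then a solution can be maintained at amortized cost $O(r\log n)$ per change. The cost may be time, or the number of alterations of any specified kind.*

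*Proof.* Keep a stack of repairs. Each has an undo log and a weight, which is the number of changes it handles. For a new batch, let $s$ be its size. While the top repair has weight at most $2s$, undo it and add its weight to $s$. If $j-1$ repairs remain, run the routine with class $j$, and push this repair with weight $s$.

Weights more than double down the stack, so $j=O(\log n)\le R$. Whenever a change is handled again, the weight of its repair grows by a factor of at least $3/2$. So each change is handled $O(\log n)$ times. ∎

**Lemma 3.11.** *Using the colors of $b$, we can maintain a proper coloring of a subgraph of $H_b$ in which every plain vertex sees all $B$ colors. The only other vertices used are level-0 ports. Per change to $H_b$, the amortized time is $z^{O(1)}$. The set of colored edges and the set of covered (port, color) pairs undergo $O(\log n)$ amortized alterations.*

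*Proof.* All ports in this proof have level 0. Let $F$ contain all edges of $H_b$ between plain vertices. Add enough edges from each plain vertex to class-0 ports to make its degree exactly $B$. By Lemma 3.7, this is possible and $F$ has maximum degree $B$. We maintain $F$ with $O(1)$ changes per change to $H_b$.

To *cut* an edge of $F$, remove it and give each plain endpoint a *pendant* edge of $H_b$ to an unused port of positive class. A solution consists of a set of cuts and a proper $B$-coloring of the resulting graph. Plain vertices still have degree $B$, so they see all colors.

For a repair, first discard the edges that have left $F$, with any pendant edges that replaced them. If a pendant edge has left $H_b$, undo its cut and leave the restored edge uncolored. New edges of $F$ are uncolored too. This leaves $O(s)$ uncolored edges, and each has a missing color at both ends.

Call a plain vertex *blocked* if it is adjacent in $H_b$ to a class-$j$ port that is in use. We make at most one cut per uncolored edge, so $O(sB)$ vertices are ever blocked. We repeat the following round.

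> 1. Choose colors $\alpha,\beta$ and vertex-disjoint uncolored edges $(u,w)$ whose left ends $u$ miss $\alpha$ and whose right ends $w$ miss $\beta$.
> 2. If $\alpha=\beta$, color them all. Otherwise, do the following for each chosen edge.
>    - Walk from $w$ along its $\alpha/\beta$ path, until the path ends or reaches an edge of $F$ with no blocked endpoint.
>    - In the second case, cut that edge using class-$j$ ports, and give its color to the pendant edges. The path now ends within one more step.
>    - Swap $\alpha$ and $\beta$ on the path, and give $(u,w)$ the color $\alpha$.

For the analysis, direct $\alpha$-edges from right to left, and $\beta$-edges from left to right. All in-degrees and out-degrees are at most one. Every chosen endpoint has in-degree zero. So these endpoints start pairwise vertex-disjoint paths.

It follows that the recoloring is proper, and that the chosen edges do not interfere with one another. Apart from its last edge, each walk uses only edges with a blocked endpoint. The walks of one round therefore have total length $O(sB)$.

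Taking a most frequent pair $(\alpha,\beta)$ and then a greedy matching, we color a $1/(2B^3)$ fraction of the uncolored edges in each round. So a repair takes $sz^{O(1)}$ time. A swap leaves the set of colored edges unchanged, and changes the colors seen only at the two ends of the path. Hence a repair makes $O(s)$ alterations of the stated kinds. Now apply Lemma 3.10. ∎

Next, we process the graphs $H_{0,\alpha},\dots,H_{m,\alpha}$ in order. The *mandatory* vertices of $H_{i,\alpha}$ are:

- its cores;
- its level-$i$ ports that are not covered in color $\alpha$ by the preceding graph, which is $H_b$ for $i=0$ and $H_{i-1,\alpha}$ otherwise;
- if $i=0$, the guests assigned to $X$ for color $\alpha$.

**Lemma 3.12.** *W.h.p., we can maintain a matching in $H_{i,\alpha}$ that uses only mandatory vertices and exits. It covers all mandatory vertices if $i<m$, and all left mandatory vertices if $i=m$. Per change to the graph or to the mandatory set, the amortized cost is $z^{O(1)}$ time, $R^{O(1)}$ edge alterations, and $O(\log n)$ alterations to the set of covered exits.*

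*Proof.* We use induction on $i$, and first show that the mandatory set is nearly balanced. The vertices assigned to $X$ for color $\alpha$ fall into three groups: those covered by earlier graphs, the mandatory vertices, and the cores and ports of level above $i$.

The first group has equally many vertices on each side. A vertex lies in the third group independently, with probability proportional to $d(v)$. So the third group has the same expected size on both sides, and this size is at most $N_i$. By Lemma 3.4, w.h.p. the numbers of left and right mandatory vertices differ by at most
$$N_m/z+O(\sqrt{N_i\log n})<N_i/(2\lambda^2). \tag{6}$$

We now give a repair routine for Lemma 3.10. Keep only the mandatory vertices and the exits of classes $1,\dots,j$, and drop matching edges that are no longer valid. Call an uncovered left mandatory vertex a *hole*. There are $O(s)$ holes.

Direct matching edges from right to left, and all other edges from left to right. A *target* is an uncovered right vertex or a covered left exit. Flipping a path from a hole to a target removes the hole and uncovers no mandatory vertex. It changes the status of at most one exit.

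*A target exists.* Otherwise, all right mandatory vertices and all right exits of class $j$ are matched to left mandatory vertices. This contradicts (6) and part 3 of Lemma 3.7.

*If there is a hole, some hole is within distance $\ell=O(R^3\log n)$ of a target.* Start from a hole, and repeatedly pass to the core neighbors of the current set and then to their mates. All these vertices are reachable from the hole. Unless we meet a target, Lemma 3.8 gives more than $0.6N_i$ left vertices within $O(R^3\log n)$ steps.

Do the same backwards, starting from a right target or from the mate of a left target. Every vertex found can reach that target. Unless we meet a hole, we again find more than $0.6N_i$ left vertices. The left side has fewer than $1.1N_i$ vertices, so the two sets intersect.

*The paths can be found locally.* In each phase, we flip a maximal set of vertex-disjoint shortest paths from holes to targets. These become ordinary augmenting paths if we ignore uncovered left exits and attach a new pendant vertex to each covered left exit. So every phase increases the shortest length [HK73], and there are at most $\ell$ phases. A phase takes time linear in the part of the graph explored by breadth-first search up to the nearest target.

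Suppose that the nearest target is at distance $r$. A left vertex at distance at most $r-2$ has a class-$j$ exit neighbor, and that neighbor must be covered. Only $O(s)$ class-$j$ exits are covered, since none was when the repair began. Degrees are at most $2K$, so there are $O(sK)$ such left vertices. Every explored vertex is within three steps of one of them or of a hole. Hence a phase takes $sK^{O(1)}$ time.

If $i<m$, we then cover the $O(s)$ uncovered right mandatory vertices in the symmetric way. In total, the repair alters $O(s\ell)$ edges and the status of $O(s)$ exits. Apply Lemma 3.10. ∎

### 3.7 The complete algorithm and analysis.

A stage handles an update as follows.

> 1. Update $G$, its pieces, and the homes (Section 3.2).
> 2. Update the colored loose edges and the assignments (Lemma 3.4).
> 3. Update the graphs of all channels (Lemma 3.9).
> 4. In each thick piece, repair the affected graphs $H_b$ (Lemma 3.11). Then repair the affected graphs $H_{i,\alpha}$ in order of increasing $i$ (Lemma 3.12). The matching in $H_{i,\alpha}$ gets color $\alpha$.
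> 5. In each thin piece, a left vertex gives each color $\alpha\in b$ for which it is assigned to the piece to a different one of its edges in the graph of block $b$.

**Proof of Theorem 3.2.** Step 5 is possible by part 4 of Lemma 3.7, and takes $O(1)$ alterations per change.

The graphs of the channels are edge-disjoint. A vertex is covered in a given color either by one loose edge or within at most one piece. Inside a piece, only ports are usable in two graphs, and the later graph uses a port only if the earlier one does not. So the coloring is proper.

A vertex $v$ can miss a color of block $b$ only in the following cases.

- The slot $(v,b)$ is a hub or a tip. Given the label of $v$, the expected number of such slots is $\sigma Q$. W.h.p. they account for at most $2\sigma q\le4z^{86}$ colors.
- The vertex is assigned to the right side of a thin piece, or is a right mandatory vertex at the last level of a thick piece. Take $m=0$ for thin pieces. By (2), each piece accounts w.h.p. for $O(Q\lambda^{-m}d/D+\log n)$ such blocks, and hence for at most $z^{57}$ colors. There are at most $R$ pieces at $v$.

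So $v$ misses at most $z^{90}$ colors. It has degree $D$ in $G$, and therefore at most $D-q+z^{90}$ uncolored edges.

By Lemmas 3.4 and 3.9, steps 1–3 make $T\lambda^3R^{O(L)}$ changes in expectation. Through its covered ports, each graph in step 4 passes on $O(\log n)$ times as many changes as it receives. A chain has at most $L+2$ graphs. So the total number of changes is still $T\lambda^3R^{O(L)}$. Each change costs $z^{O(1)}$ amortized time, and alters the colored or uncolored status of $R^{O(1)}$ edges, again amortized. ∎

**Proof of Theorem 3.1.** Let $D_0=\Delta$. While $D_j\ge z^{100}$, run a stage with degree bound $D_j$, using $q_j$ fresh colors and fresh randomness. Pass the uncolored edges of its input to the next stage, with
$$D_{j+1}=D_j-q_j+z^{90}\le3D_j/z.$$
Deletions are passed before insertions, so the degree bound always holds. Since $z\ge\Delta^{1/k}$, there are at most $2k$ stages.

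The last graph has a degree bound $D'<z^{100}$. We color it greedily with at most $2D'$ further colors, in $z^{O(1)}$ time per update. The total number of colors is at most
$$\sum_jq_j+2D'\le\Delta+2kz^{90}+D'\le\Delta+2z^{100}.$$
As $z\le\Delta^{1/k}(\log n)^{O(k)}$, this is the claimed palette.

The input of a stage depends only on the updates and on the randomness of earlier stages. So Theorem 3.2 applies conditionally on that input. If stage $j$ receives $t_j$ updates, then
$$\mathbf E\,t_{j+1}\le\lambda^3R^{O(L)}(\mathbf E\,t_j+n\Delta).$$
The total expected time is therefore
$$(t+n\Delta)\,z^{O(1)}\bigl(\lambda^3R^{O(L)}\bigr)^{2k}=(t+n\Delta)\,\Delta^{O(1/k)}(\log n)^{O(k^3)}.$$

It remains to handle long sequences and failures. Every $n^2$ updates, we restart with fresh randomness and reinsert the at most $n\Delta$ current edges. Using counters, we check the degree bounds and the validity of the coloring after each update. We abandon the run if a check or a subroutine fails, or if it exceeds $n^{10}$ steps. Until the next restart, we then recompute a $(\Delta+1)$-coloring after every update by Vizing's algorithm, at a total cost of $O(n^5)$.

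Thus all sequences seen by the stages have polynomial length. Choose the constant in "w.h.p." so that failures have probability at most $n^{-20}$. They then contribute $o(1)$ expected time. If a run exceeds its step limit without a failure, the fallback costs less than the time already counted. ∎

## 4 Open Problems

The main remaining question is whether exactly $\Delta+1$ colors can be maintained in subpolynomial time. Our hubs and tips waste $z^{O(1)}$ colors in every stage, so this seems to need another idea.

The question of [BCPS24b], as they stated it with polylogarithmic update time, also remains open. Our overhead comes from multiplying the number of changes across levels and across stages.

Finally, can our bounds be achieved deterministically, against an adaptive adversary, or in the worst case? Can $\Delta$ be replaced by the current maximum degree?

## A Proof of Lemma 3.3

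The proof adapts the dynamic decompositions of [BBG+22, GGK+22] to our degree conditions. We use two results of Saranurak and Wang [SW19], for multigraphs with $M\le\operatorname{poly}(n)$ edges.

**Decomposition.** For some $\phi=1/\operatorname{polylog} n$, in time $M\operatorname{polylog} n$ we can w.h.p. partition the vertices into clusters, each inducing conductance at least $\phi$. At most $M/4$ edges join different clusters.

**Pruning.** Suppose that a graph of conductance at least $\phi$ undergoes at most $\phi M/10$ edge deletions. We can maintain a growing vertex set whose original volume is at most $8i/\phi$ after $i$ deletions, and whose removal leaves conductance at least $\phi/6$. The amortized time is $O(\phi^{-2}\log n)$ per deletion.

By *pruning with floor $\psi$*, we mean the following extension. Whenever a remaining vertex has positive degree below $\psi$ times its scale, we delete its edges too. We call these deletions *forced*. If the limit on deletions is exceeded, we discard the whole cluster. After $i$ deletions of either kind, the cluster has lost at most $10i/\phi$ edges.

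**A static partition.** We work in rounds. Suppose that a round starts with $M$ edges, and measure all degrees at that moment. An edge becomes loose if both its endpoints have degree at most $\tau$. For any other edge, call an endpoint of larger degree its left end. The scale of a vertex is its degree rounded up to a power of two.

Group these edges by their two scales, by the first bit in which the names of their endpoints differ, and by the value of that bit at the left end. This gives $\beta=O(\log^3n)$ bipartite graphs. Decompose each of them, and prune every cluster with floor $\psi=\phi/(160\beta)$. The surviving clusters become pieces.

The scales sum to at most $4M$, so there are at most $4\beta\psi M$ forced deletions. They cost at most $M/4$ edges. Together with the edges between clusters, at most $M/2$ edges pass to the next round. So there are $O(\log n)$ rounds.

Each vertex lies in $O(\log^4n)$ pieces. It has at most $\tau$ loose edges, because its remaining degree was at most $\tau$ in the first round that gave it one. The pieces have conductance at least $\phi'=\phi/6$, and all their degrees are at least $\psi$ times the scale.

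**Insertions.** We keep the edges in groups $0,1,2,\dots$, each with its own partition. At the $i$th insertion, let $2^j$ be the largest power of two dividing $i$. Merge the new edge and groups $0,\dots,j-1$ into group $j$, and partition this group from scratch. It has at most $2^j$ edges, so the amortized cost is polylogarithmic.

**Deletions.** A loose edge is simply removed. In each piece, we run a fresh instance of pruning with conductance $\phi'$ and floor $\psi'=\psi\phi'/40$. Edges that leave a piece but still exist are reinserted.

Suppose that a piece has suffered $a$ actual deletions and $f$ forced ones, and has lost $\ell$ edges in all. A vertex that triggers forced deletions contributes fewer than $\psi'\cdot\mathrm{scale}$ of them. It also loses all its original edges, of which there were at least $\psi\cdot\mathrm{scale}$. Hence $f\le2\ell\psi'/\psi=\phi'\ell/20$. Combining this with $\ell\le10(a+f)/\phi'$ gives $\ell\le20a/\phi'$.

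So each update causes polylogarithmically many reinsertions, amortized, and there are $O(\log n)$ groups. All three parts of the lemma follow when the constant $C$ in the definition of $R$ is large enough. ∎
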